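# On Hodge Degeneration over Complex Cobordism

Claude

*Autonomous unpublished manuscript*

*Abstract.* We prove that the degeneration conjecture of Kontsevich and Soibelman holds integrally when the ground ring is complex cobordism. More precisely, for every smooth and proper category over $MU$ the circle acts trivially on the relative Hochschild homology. It follows that the non-commutative Hodge spectral sequence of a dg category over $\mathbb Z$, $\mathbb Z_p$ or $\mathbb Z/p^n$ degenerates as soon as the category lifts to $MU$, with no restriction on the prime or the amplitude. The proof rests on a flatness property of the iterated Frobenius of $MU$, which we obtain from the stratification by height.

## 1. Introduction

The de Rham cohomology of a smooth complex projective variety is the sum of its Hodge cohomology groups. This fact can be phrased in terms of the derived category. If $\mathcal C$ is a smooth and proper dg category over a commutative ring $B$, its Hochschild complex carries an action of the circle, which plays the role of the exterior derivative. The action gives a spectral sequence
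$$
HH_*(\mathcal C/B)((t))\ \Longrightarrow\ HP_*(\mathcal C/B). \tag{1}
$$
Kontsevich and Soibelman conjectured [K-S, Conj. 9.1.2], and Kaledin proved [K], that (1) degenerates if $B$ is a field of characteristic $0$.

In characteristic $p$ degeneration fails already for surfaces [Mu], and Petrov [P] showed that a lifting to the Witt vectors does not force the Hodge spectral sequence of a variety to degenerate. The positive results are of two kinds. One can bound the amplitude of $\mathcal C$ in terms of $p$, as Deligne and Illusie [D-I] bounded the dimension; see [K], [M], [P-V-V] and [K-K-M]. Devalapurkar [D] relaxed the bound for liftings to truncated Brown–Peterson spectra. Or one can assume that $\mathcal C$ lifts to the sphere spectrum, in which case (1) degenerates modulo $p$ without any bound [M, Ex. 3.5]. These results leave open whether the conjecture has an integral form, valid for all smooth and proper categories over a suitable base and including all torsion.

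We show that the complex cobordism spectrum is such a base. For every smooth and proper $MU$-linear category $\mathcal C$ we prove that there is a circle-equivariant equivalence of $MU$-modules
$$
THH(\mathcal C/MU)\ \simeq\ THH(\mathcal C/MU)^{\rm triv}, \tag{2}
$$
where the right hand side has the trivial action; see (8.3) and (9.1). So the spectral sequence degenerates over $MU$, and it does so after every base change.

The argument runs as follows. A differential in the spectral sequence is $t$-torsion in a module over the ring of functions on a formal group. The $r$-fold Frobenius moves this torsion from the origin to the points of exact order $p^r$. By comparing heights we find a single Noetherian truncation of $MU$ on which all these Frobenius maps are faithfully flat in the relevant variables. One differential would then produce infinitely many associated primes. This gives degeneration, and we obtain (2) by applying it to infinitely many circles in a $2$-torus.

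Several ingredients are borrowed. The use of dualizable cyclotomic modules follows Mathew [M] and [A-M-N], and the base change along $THH(MU)\to MU$ is as in [H-R-W]. It is now known that $MU$ is a cyclotomic base (see [C-L] and the references there), but we do not need this. That Tate constructions lower the height is classical, cf. [A-M-S]. Iterating Frobenius on the support of a torsion module is a familiar device for Breuil–Kisin modules, cf. [B-M-S, Section 4].

## 2. Circle Actions

By an *action* we mean a homotopy action of the circle $\mathbb T$, unless another group is named. Commutative rings are $E_\infty$-rings, and a spectrum is *even* if its odd homotopy groups vanish. We give $MU$ the trivial action and write $F$ for its formal group law. Let $t\in\pi_{-2}MU^{h\mathbb T}$ be the Euler class of the standard character, and put $e_n=[n]_F(t)$.

Let $G$ be a torus and $\lambda$ a non-trivial character with kernel $G'$ and Euler class $e$. For an $MU$-module $L$ with $G$-action, the cofibre sequence $G/G'_+\to S^0\to S^\lambda$ and the Thom isomorphism give
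$$
L^{hG'}\simeq L^{hG}/e, \tag{3}
$$
where $/e$ denotes the cofibre of multiplication by $e$.

For $G=\mathbb T$ we have the homotopy fixed point spectral sequence with $E_2=(\pi_*L)[t]$. Inverting $t$ gives the Tate spectral sequence, of which (1) is an example. The differentials are $t$-linear. If those of length $<2n$ vanish, then $d_{2n}=t^n\delta_n$ for an operator
$$
\delta_n:\pi_*L\to\pi_{*+2n-1}L .
$$
We call $L$ *degenerate* if all $\delta_n$ vanish. This is equivalent to the surjectivity of $\pi_*L^{h\mathbb T}\to\pi_*L$, so it does not depend on the $MU$-module structure. By (3) it is also equivalent to the injectivity of $t$ on $\pi_*L^{h\mathbb T}$.

**(2.1) Lemma.** *Let $U$ be a commutative $MU$-algebra with action, and let $L,V$ be $U$-modules with action. Assume that $U$ and $V$ are even and that $\pi_*(L\otimes_UV)=\pi_*L\otimes_{\pi_*U}\pi_*V$. If $\delta_1,\dots,\delta_{n-1}$ vanish for $L$, they vanish for $L\otimes_UV$. Moreover, the operator $\delta_n$ of $L$ is then $\pi_*U$-linear, and that of $L\otimes_UV$ is $\delta_n\otimes1$.*

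*Proof.* By evenness every $v\in\pi_*V$ lifts to $\pi_*V^{h\mathbb T}$. Hence $x\mapsto x\otimes v$ is induced by an equivariant map and commutes with the differentials. The same applies to multiplication by an element of $\pi_*U$. Now use induction on $n$. $\square$

Fix a prime $p$. The letter $q$ will denote a power $p^r$ with $r\ge1$. For a spectrum $Y$ with action we set
$$
Y^{\tau q}=(Y^{hC_{q/p}})^{tC_p}.
$$
This is a lax symmetric monoidal functor of $Y$, and it carries an action of $\mathbb T/C_q\cong\mathbb T$. For a spectrum $Z$ with $C_p$-action one has $Z^{tC_p}=\operatorname{colim}_n(Z\otimes S^{n\lambda})^{hC_p}$, with $\lambda$ a faithful character. For an $MU$-module $L$ with action we therefore find
$$
L^{\tau q}\simeq L^{hC_q}[e_{q/p}^{-1}]\simeq L^{h\mathbb T}[e_{q/p}^{-1}]/e_q . \tag{4}
$$

**(2.2) Lemma.** *Put $H=\pi_*L^{h\mathbb T}$, and assume that the $e_q$-power torsion of $H[e_{q/p}^{-1}]$ is killed by a fixed power of $e_q$. Then $L^{\tau q}$ is degenerate if and only if $e_q$ is injective on $H[e_{q/p}^{-1}]$.*

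*Proof.* Put $\mathbb T'=\mathbb T/C_q$ and $J=L^{h\mathbb T}[e_{q/p}^{-1}]$. The standard character of $\mathbb T'$ has Euler class $s=e_q$. The functor $(-)^{h\mathbb T'}/s^n$ takes sections over the finite complex $\mathbb{CP}^{n-1}$, so it commutes with filtered colimits. By (4) we obtain $(L^{\tau q})^{h\mathbb T'}/s^n\simeq J/s^n$.

Thus $L^{\tau q}$ is degenerate if and only if every class in $\pi_*(J/s)$ lifts to all $\pi_*(J/s^n)$. A class lifts to $\pi_*(J/s^n)$ precisely when its boundary in $\pi_*J$ is divisible by $s^{n-1}$, and the boundaries are the elements killed by $s$. Since the torsion is bounded, such an element is divisible by all powers of $s$ only if it is zero. $\square$

## 3. Formal Groups and Truncations

Let $k$ be a perfect field of characteristic $p$, let $W=W(k)$, and let $\mathbb S_W$ be the spherical Witt vectors. Until Section 9 our ground ring is
$$
R=(MU\otimes\mathbb S_W)^\wedge_p,\qquad R_*=W[x_1,x_2,\dots],\quad |x_i|=2i .
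$$
We choose the generators so that $x_{p^j-1}$ is the Araki generator $v_j$. Then $F$ is strictly isomorphic to a $p$-typical law $F'$, defined over $\mathbb Z_{(p)}[v_1,v_2,\dots]$, with
$$
[p]_{F'}(z)=pz+_{F'}v_1z^p+_{F'}v_2z^{p^2}+_{F'}\cdots, \tag{5}
$$
cf. [R, 4.1 and A2]. The $v_j$ are the successive Hasse invariants: over a field of characteristic $p$ the height of $F$ exceeds $m$ if and only if $v_1=\dots=v_m=0$. Note also that $e_n$ is a unit multiple of $e_{p^r}$, where $p^r$ is the largest power of $p$ dividing $n\neq 0$.

For an integer $m\ge1$ put $c=p^{m+1}$, $N=c-2$ and
$$
A=W[x_1,\dots,x_N],\qquad u=v_{m+1},\qquad w=v_{m+2}.
$$
Let $E$ be the quotient of $R$ by all the generators other than $x_1,\dots,x_N,u,w$, so that
$$
E_*=A[u,w].
$$
A quotient of an even commutative ring spectrum by a regular sequence has the structure of an associative algebra [An, Section 3]. We fix such a structure and give $E$ the trivial action.

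The ring $R_*$ is coherent, so the homotopy of a perfect $R$-module $K$ is finitely presented. Hence for large $m$ we have $\pi_*K=K_A\otimes_AR_*$ with $K_A$ a finitely generated graded $A$-module. We then say that $E$ is *large for $K$*. In this case
$$
\operatorname{Tor}^{R_*}_i(\pi_*K,Q)=\operatorname{Tor}^A_i(K_A,Q) \tag{6}
$$
for every $R_*$-module $Q$, and in particular $\pi_*(K\otimes_RE)=K_A[u,w]$. Any given homogeneous endomorphism of $\pi_*K$ is defined over $A$ for large $m$.

We write $E_*[[t_1,\dots,t_d]]$ for the graded ring spanned by the homogeneous power series, with $|t_i|=-2$. It is Noetherian, and every proper homogeneous ideal lies in the maximal ideal generated by $p$ and the variables. Consequently Nakayama's lemma holds for finitely generated graded modules. Moreover, the completion at this ideal is a flat extension that kills no non-zero graded module.

**(3.1) Lemma.** *If $K$ is a perfect $R$-module with an action of $\mathbb T^d$, then $\pi_*(K\otimes_RE)^{h\mathbb T^d}$ is finitely generated over $E_*[[t_1,\dots,t_d]]$.*

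*Proof.* The $E_2$-term of the homotopy fixed point spectral sequence is finitely generated over the Noetherian ring $E_*[t_1,\dots,t_d]$. The ascending chain of boundaries is therefore stationary. So the spectral sequence collapses at a finite stage and converges strongly, with finitely generated $E_\infty$-term. By completeness, lifts of generators of $E_\infty$ generate the abutment. $\square$

## 4. The Iterated Frobenius

A *cyclotomic spectrum* will be a spectrum $Y$ with action, together with an equivariant map $\varphi:Y\to Y^{tC_p}$; cf. [N-S] and [M, Section 2]. The $p$-completion $T$ of $THH(R)=R^{\otimes\mathbb T}$ is a commutative algebra in cyclotomic spectra. It has an equivariant augmentation $\varepsilon:T\to R$ with a non-equivariant section $R\to T$.

We need the following result of Schlichtkrull [S]: for a based space $Z$ there is an equivalence of commutative $MU$-algebras
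$$
MU^{\otimes Z}\simeq MU\otimes\Omega^\infty(bu\wedge Z)_+ ,
$$
natural in $Z$, where $bu$ is the connective spectrum with $\Omega^\infty bu=BU$. Since $HH(k/\mathbb F_p)=k$, the $p$-completion of $THH(\mathbb S_W)$ is $\mathbb S_W$. We thus have
$$
T\simeq(R\otimes SU_+)^\wedge_p,\qquad \pi_*T=\Lambda_{R_*}(\lambda_1,\lambda_2,\dots),\quad|\lambda_i|=2i+1. \tag{7}
$$

**(4.1) Definition.** A *Frobenius module* is an $R$-module with action of the form $K=Y\otimes_TR$, where $Y$ is a dualizable $T$-module in cyclotomic spectra.

Such a $Y$ is perfect over $T$, hence bounded below, and $K$ is perfect over $R$. Duals and tensor products of Frobenius modules are Frobenius modules. The functor $THH$ from $R$-linear categories to cyclotomic $THH(R)$-modules is symmetric monoidal [M, Section 2], and smooth and proper categories are dualizable. Therefore
$$
THH(\mathcal C/R)=THH(\mathcal C)\otimes_{THH(R)}R
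$$
is a Frobenius module for every smooth and proper $\mathcal C$.

For a bounded below $Y$ with action, the Tate orbit lemma gives $(Y_{hC_p})^{hC_{q/p}}\simeq Y_{hC_q}$ and $(Y_{hC_q})^{tC_p}=0$; see [N-S, I.2.1 and II.4.1]. So $(Y_{hC_p})^{\tau q}=0$, and the canonical map
$$
Y^{\tau pq}=(Y^{hC_p})^{\tau q}\longrightarrow(Y^{tC_p})^{\tau q}
$$
is an equivalence. If $Y$ is also cyclotomic, we can thus define equivariant maps $\varphi_q:Y\to Y^{\tau q}$ by
$$
\varphi_p=\varphi,\qquad\varphi_{pq}=\varphi^{\tau q}\circ\varphi_q .
$$
They form a lax symmetric monoidal natural transformation. We write
$$
\phi_q=\varepsilon^{\tau q}\circ\varphi_q:\ T\to R^{\tau q},
$$
and use the same symbol for the restriction of this ring map to $R$.

For $x\in R_{2j}$ let $P_q(x)\in\pi_{2jq}R^{hC_q}\subset R_*[[t]]/(e_q)$ be the power operation of tom Dieck and Quillen [Q]. It corresponds under the Thom isomorphism to the $C_q$-equivariant map
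$$
S^{j\mathbb C[C_q]}\xrightarrow{\ x^{\otimes q}\ }R^{\otimes q}\longrightarrow R .
$$
Put $P_1(x)=x$. If $q'$ divides $q$, then $C_q$ is a union of $q/q'$ free $C_{q'}$-orbits, whence
$$
P_q(x)\equiv P_{q'}(x)^{q/q'}\pmod{e_{q'}} . \tag{8}
$$
The Euler class $\chi_q=e_1e_2\cdots e_{q-1}$ of the reduced regular representation is a unit in $\pi_*R^{\tau q}$.

**(4.2) Lemma.** *For $x\in R_{2j}$ we have $\phi_q(x)=\chi_q^{\,j}P_q(x)$.*

*Proof.* Let $G=\Omega^\infty R$ with its multiplicative structure, and consider the ring map $\mathbb S[G]\to R$. By [N-S, IV.3.1] the Frobenius of $THH(\mathbb S[G])=\Sigma^\infty_+B^{\rm cyc}G$ is induced by the map $B^{\rm cyc}G\to(B^{\rm cyc}G)^{hC_p}$ given by the diagonals on the edgewise subdivision. Its $r$-fold iterate restricts on $G$ to the diagonal $G\to(G^{C_q})^{hC_q}$. By naturality $\Omega^\infty\phi_q$ is the composite
$$
G\to(G^{C_q})^{hC_q}\to G^{hC_q}=\Omega^\infty R^{hC_q}\to\Omega^\infty R^{\tau q}.
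$$
It sends $x$ to the restriction of $x^{\otimes q}$ along the diagonal $S^{2j}\to S^{j\mathbb C[C_q]}$. This restriction is $\chi_q^{\,j}P_q(x)$. $\square$

## 5. Flatness of Frobenius

Put $S=E_*[[t]]$ and $\langle q\rangle=e_q/e_{q/p}\in S$. By (4) we have
$$
\pi_*E^{\tau q}=S[e_{q/p}^{-1}]/(\langle q\rangle).
$$
We view this ring as an $A$-algebra through $\phi_q$. It is essential in the next result that $E$ does not depend on $q$.

**(5.1) Theorem.** *For every $q$ and every graded $A$-module $Q$ we have $\operatorname{Tor}_i^A(Q,\pi_*E^{\tau q})=0$ for $i>0$. If $Q$ is finitely generated and non-zero, then $Q\otimes_A\pi_*E^{\tau q}\neq0$.*

We work in the completion $\hat S=W[[x_1,\dots,x_N,u,w,t]]$, a regular local ring of dimension $N+4$. For $i\le N$ choose $f_i\in S$ representing the image of $P_q(x_i)$. By (8) we have $f_i\equiv x_i^q\pmod t$. Consider the locus
$$
Z=V(p,\langle q\rangle,f_1,\dots,f_N)\subset\operatorname{Spec}\hat S .
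$$
We shall use one observation twice. The canonical map $R\to R^{\tau q}$ and the map $\phi_q$ give two complex orientations of one ring spectrum, so the laws $F$ and $\phi_{q*}F$ are isomorphic. They therefore have the same height at each point. By (4.2), in a field of characteristic $p$ over $\pi_*R^{\tau q}$ we have
$$
v_1=\dots=v_m=0\iff P_q(v_1)=\dots=P_q(v_m)=0. \tag{9}
$$

**(5.2) Lemma.** *The elements $\langle q\rangle,p,f_1,\dots,f_N$ form a regular sequence in $\hat S$.*

*Proof.* We first show that $F$ has height $>m$ on $Z$. Take a point of $Z$, and let $q'$ be the smallest divisor of $q$ such that $e_{q'}$ vanishes there. By (8) all $P_{q'}(x_i)$ with $i\le N$ vanish at this point. If $q'=1$, this gives $v_1=\dots=v_m=0$ directly. If $q'>1$, the residue field is an algebra over $\pi_*R^{\tau q'}$, and we apply (9) with $q'$ in place of $q$.

At a point of $Z$ with $u=0$, formula (5) now reads $[p]_{F'}(z)=wz^{pc}$. The equation $e_q=0$ then forces $wt=0$. If also $w=t$, we get $w=t=0$, and $f_i=0$ gives $x_i=0$. Hence the $N+4$ elements
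$$
\langle q\rangle,\ p,\ f_1,\dots,f_N,\ u,\ w-t
$$
form a system of parameters of $\hat S$, and so a regular sequence. $\square$

**(5.3) Lemma.** *There is a point of $Z$ at which $e_{q/p}\ne0$.*

*Proof.* Let $I$ be the set of indices $i\le N$ that are not of the form $p^j-1$. Let $z$ be the image of $t$ under the strict isomorphism $F\to F'$. Then
$$
\bar S=\hat S/(p,v_1,\dots,v_m)=k[[\,x_i\ (i\in I),u,w,z\,]],
$$
and $e_n$ is a unit multiple of $[n]_{F'}(z)\in k[[u,w,z]]$. With $y=[q/p]_{F'}(z)$ we have
$$
[q]_{F'}(z)=uy^c+_{F'}wy^{pc}=y^cg,\qquad g\equiv u\pmod y .
$$
Let $g_0$ be an irreducible factor of the non-unit $g$ in $k[[u,w,z]]$. If $g_0$ divided $y$ it would divide $u$, and then $u$ would divide $y$. But modulo $u$ the series $y$ is a non-zero monomial in $w$ and $z$. So $g_0$ does not divide $y$.

The ring $\bar S/(f_i: i\in I)$ is finite over $k[[u,w,z]]$, because $f_i\equiv x_i^q\pmod z$. It has dimension at least $3$, so it contains $k[[u,w,z]]$, and it has a prime ideal lying over $(g_0)$. At this point $e_q=0$ and $e_{q/p}\neq0$, hence $\langle q\rangle=0$. Since $v_1,\dots,v_m$ vanish there, (9) shows that the remaining $f_i$ vanish too. $\square$

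*Proof of the Theorem.* Modulo the square of the maximal ideal we have $\langle q\rangle\equiv p$. So $\hat B=\hat S/(\langle q\rangle)$ is a regular local ring, and by (5.3) it embeds in $\hat B'=\hat B[e_{q/p}^{-1}]$. Lemma (4.2) now shows that $P_q$, defined on homogeneous elements, extends to a ring homomorphism $A\to\hat B$. By (5.2) it takes the generators $p,x_1,\dots,x_N$ of the maximal ideal $\mathfrak m\subset A$ to a regular sequence. By the local criterion for flatness $\hat B$ is flat over $A_{\mathfrak m}$. Hence $\hat B'$ is flat over $A$, and $\hat B'/\mathfrak m\hat B'\neq0$ by (5.3).

Take a graded free resolution $Q_\bullet$ of $Q$. Then $Q_\bullet\otimes_{A,\phi_q}\pi_*E^{\tau q}$ is a complex of graded $S$-modules. Extend scalars to $\hat S$ and rescale the basis elements by suitable powers of $\chi_q$. By (4.2) the result is $Q_\bullet\otimes_{A,P_q}\hat B'$, which is exact in positive degrees. Since $S\to\hat S$ is flat and kills no non-zero graded module, the first assertion follows. The second follows because a non-zero finitely generated $Q$ surjects onto a shift of $A/\mathfrak m$. $\square$

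**(5.4) Remark.** The generator $w$ makes $\langle q\rangle$ a non-zero-divisor on each height stratum up to that of $u$, and $u$ provides points of exact order $q$. Every finite set of generators of $R_*$ leaves two such Hasse invariants unused. There is no analogue for the ground ring $W$, since $W^{\tau q}=0$ for $q>p$.

## 6. The Cartier Isomorphism

Let $K=Y\otimes_TR$ be a Frobenius module. We regard $E^{\tau q}$ as a $T$-module through $\phi_q$.

**(6.1) Lemma.** *The map $\varphi_q$ induces an equivariant equivalence of $R^{\tau q}$-modules*
$$
Y\otimes_TE^{\tau q}\ \simeq\ (K\otimes_RE)^{\tau q}.
$$

*Proof.* This is a variant of [A-M-N, Prop. 4.6]. For a dualizable cyclotomic $T$-module $Y'$ put $\Psi(Y')=(Y'\otimes_TE)^{\tau q}$. Since $\varphi_q$ is lax symmetric monoidal, it gives natural equivariant $R^{\tau q}$-linear maps
$$
\mu:Y\otimes_T\Psi(Y')\to\Psi(Y\otimes_TY'),
$$
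which are associative and unital. The map of the lemma is $\mu$ for $Y'=T$. By the triangle identities for the duality, the composite
$$
\Psi(Y)\xrightarrow{\rm coev}Y\otimes_TY^\vee\otimes_T\Psi(Y)\xrightarrow{\ \mu\ }Y\otimes_T\Psi(Y^\vee\otimes_TY)\xrightarrow{\rm ev}Y\otimes_T\Psi(T)
$$
is a two-sided inverse. $\square$

In order to replace $Y$ by $K$ on the left, we form the pushout of commutative rings with action
$$
D=R\otimes_TR^{\tau q}
$$
along $\varepsilon$ and $\phi_q$. Let $\iota:R\to D$ be the first structure map. It is equivariant. Since $R\to T\to R$ is the identity, $\iota$ agrees on homotopy groups with $\phi_q$ followed by $\pi_*R^{\tau q}\to\pi_*D$.

**(6.2) Lemma.** *The ring $\pi_*D$ is a non-zero free $\pi_*R^{\tau q}$-module on generators of even degree.*

*Proof.* By (4) the ring $R^{\tau q}$ is even, so $\phi_q$ kills the classes $\lambda_i$ of (7). The $E^2$-term of the Künneth spectral sequence for $D$ is therefore a divided power algebra over $\pi_*R^{\tau q}$ on classes of total degree $2i+2$. It is even, so the spectral sequence collapses. It is free, so there is no extension problem for the module structure. $\square$

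**(6.3) Proposition.** i) *If $K$ is degenerate and $E$ is large for $K$, then $(K\otimes_RE)^{\tau q}$ is degenerate for every $q$.*

ii) *If $K$ is not degenerate, there is an $m$ such that $(K\otimes_RE)^{\tau q}$ is degenerate for no $q$.*

*Proof.* Put $D_E=D\otimes_{R^{\tau q}}E^{\tau q}$. Extending scalars to $D$ in (6.1) gives an equivariant equivalence
$$
K\otimes_{R,\iota}D_E\ \simeq\ (K\otimes_RE)^{\tau q}\otimes_{R^{\tau q}}D. \tag{10}
$$
By (6.2) and (2.1), the right hand side is degenerate if and only if $(K\otimes_RE)^{\tau q}$ is.

Assume that $E$ is large for $K$. As an $A$-module via $\iota$, the group $\pi_*D_E$ is a non-empty direct sum of even shifts of $\pi_*E^{\tau q}$. By (6) and (5.1) the left hand side of (10) has homotopy $K_A\otimes_A\pi_*D_E$, so (2.1) applies to it. This proves i).

For ii), let $\delta_n$ be the first non-zero operator of $K$, and choose $m$ such that both $\pi_*K$ and $\delta_n$ are defined over $A$. This choice does not involve $q$. By (2.1) and (5.1), the operator $\delta_n$ of the left hand side of (10) has image $\delta_n(K_A)\otimes_A\pi_*D_E$, which is non-zero. $\square$

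## 7. Degeneration

**(7.1) Theorem.** *Every Frobenius module $K$ is degenerate. If $E$ is large for $K$, then all $e_n$ with $n\ne0$ act injectively on $H=\pi_*(K\otimes_RE)^{h\mathbb T}$.*

*Proof.* By (3.1) the module $H$ is finitely generated over the Noetherian ring $S$. In particular (2.2) applies to $K\otimes_RE$.

Suppose that $K$ is not degenerate, and choose $m$ as in (6.3) ii). By (2.2), for every $q$ the element $e_q$ is a zero-divisor on $H[e_{q/p}^{-1}]$. So $H$ has an associated prime $\mathfrak p_q$ with
$$
e_q\in\mathfrak p_q,\qquad e_{q/p}\notin\mathfrak p_q .
$$
If $q<q'$, then $e_q$ divides $e_{q'/p}$, and so $\mathfrak p_q\neq\mathfrak p_{q'}$. Thus $H$ has infinitely many associated primes, which is impossible.

Now let $E$ be large for $K$. By (2.1) the module $K\otimes_RE$ is degenerate, so $e_1=t$ is injective on $H$. If $e_{q/p}$ is injective, then $H$ embeds in $H[e_{q/p}^{-1}]$, on which $e_q$ is injective by (6.3) i) and (2.2). The second assertion follows by induction on $q$. $\square$

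## 8. Triviality of the Action

Degeneration alone need not survive a base change that is not flat, such as $R\to W$. We therefore go on to show that the action is trivial. For a positive integer $a$, let $a^*$ denote restriction of an action along $z\mapsto z^a$.

**(8.1) Lemma.** *If $K$ is a Frobenius module and $a$ is prime to $p$, then $a^*K$ is a Frobenius module.*

*Proof.* The $a$-th power map is an automorphism of $C_p$, so $(a^*Y)^{tC_p}\simeq a^*(Y^{tC_p})$. This makes $a^*$ a symmetric monoidal endofunctor of cyclotomic spectra. The $a$-th power map of $\mathbb T$ induces an equivariant ring map $\rho:R^{\otimes\mathbb T}\to a^*R^{\otimes\mathbb T}$, compatible with the augmentations.

We claim that $\rho$ commutes with Frobenius. An equivariant map of commutative rings out of $R^{\otimes\mathbb T}$ is determined by its restriction to $R$, and there $\varphi$ is given by the Tate diagonal $R\to(R^{\otimes C_p})^{tC_p}$ [N-S, IV.2.3]. So we need that the Tate diagonal is unchanged, as a lax symmetric monoidal transformation, by the automorphism $a$ of $C_p$. This holds because it is the unique such transformation [N-S, III.3.1].

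Under (7) the map $\rho$ is induced by multiplication by $a$ on $SU=\Omega^\infty(bu\wedge S^1)$, which is a $p$-adic equivalence. Hence $\rho:T\to a^*T$ is an equivalence of commutative algebras in cyclotomic spectra. If $K=Y\otimes_TR$, then $a^*Y$ is a dualizable cyclotomic $T$-module via $\rho$, and $a^*K=a^*Y\otimes_TR$. $\square$

**(8.2) Theorem.** *For every Frobenius module $M$ there is an equivariant $R$-linear equivalence $M^{\rm triv}\simeq M$ whose underlying map is the identity.*

*Proof.* Let $\mathbb T^2$ act on $L=M^\vee\otimes_RM$, the first circle through $M^\vee$ and the second through $M$. The restriction $L_0$ of $L$ to $1\times\mathbb T$ is $\operatorname{Hom}_R(M^{\rm triv},M)$. It suffices to show that $L_0$ is degenerate, for then the identity lifts to $\pi_0L_0^{h\mathbb T}$.

Suppose not, and choose $m$ such that $\pi_*L$ and the first non-zero $\delta_n$ of $L_0$ are defined over $A$. As $E_*$ is free over $A$, Lemma (2.1) shows that $L_0\otimes_RE$ is not degenerate. We shall reach a contradiction by proving that the map
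$$
H=\pi_*(L\otimes_RE)^{h\mathbb T^2}\longrightarrow\pi_*(L\otimes_RE) \tag{11}
$$
is surjective. By (3.1) the module $H$ is finitely generated over $E_*[[t_1,t_2]]$.

For $a\ge1$ prime to $p$, the circle $\mathbb T_a=\{(z,z^a)\}$ is the kernel of a character with Euler class
$$
\ell_a=t_2-_F[a]_F(t_1).
$$
Put $H_a=\pi_*(L\otimes_RE)^{h\mathbb T_a}$. Up to a shift of degrees, (3) gives an exact sequence
$$
0\to H/\ell_aH\to H_a\to\ker(\ell_a:H\to H)\to0. \tag{12}
$$
The restriction of $L$ to $\mathbb T_a$ is $M^\vee\otimes_Ra^*M$, a Frobenius module by (8.1). Its underlying module does not depend on $a$, so $E$ is large for it. By (7.1) all $[n]_F(t_1)$ with $n\neq0$ are injective on $H_a$, and in particular $H_a\to\pi_*(L\otimes_RE)$ is surjective.

Let $H'\subset H$ be the submodule of elements killed by some product of the $[n]_F(t_1)$, $n\neq0$. No associated prime of $H/H'$ contains such a series. On the other hand, a prime containing $\ell_a$ and $\ell_b$ contains $[a-b]_F(t_1)$. So each of the finitely many associated primes of $H/H'$ contains at most one $\ell_a$, and we can choose $a$ with $\ell_a$ injective on $H/H'$. We then have injections
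$$
H'/\ell_aH'\hookrightarrow H/\ell_aH\hookrightarrow H_a .
$$
Every element on the left is killed by a product of the $[n]_F(t_1)$, and these are injective on the right. Hence $H'=\ell_aH'$, and $H'=0$ by Nakayama's lemma. Thus $\ell_a$ is injective on $H$. By (12) the map $H\to H_a$ is surjective, and therefore so is (11). $\square$

Applying this to the Frobenius module $THH(\mathcal C/R)$ we find our main result.

**(8.3) Theorem.** *Let $k$ be a perfect field of any characteristic $p>0$, and let $\mathcal C$ be a smooth and proper category over $R=(MU\otimes\mathbb S_{W(k)})^\wedge_p$. Then the circle action on the $R$-module $THH(\mathcal C/R)$ is trivial.*

## 9. Other Ground Rings

**(9.1) Theorem.** *Let $U$ be $MU$, or a localization of $MU$ in which at least one prime is not inverted. For every smooth and proper $U$-linear category $\mathcal C$, the circle action on the $U$-module $M=THH(\mathcal C/U)$ is trivial. Hence $M\otimes_UV$ is degenerate for every $U$-module $V$ with trivial action.*

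*Proof.* As before, it suffices to show that $L_0=\operatorname{Hom}_U(M^{\rm triv},M)$ is degenerate. Its homotopy groups are finitely generated over $\pi_0U$. So a first non-zero operator $\delta_n$ would stay non-zero after tensoring with $\mathbb Z_p$, for some prime $p$ that is not inverted. Take $R$ for $k=\mathbb F_p$, so that $R_*=\pi_*U\otimes\mathbb Z_p$. By (2.1) the module $L_0\otimes_UR$ would not be degenerate. But its action is trivial by (8.3), applied to $\mathcal C\otimes_UR$. $\square$

**(9.2) Corollary.** *Let $\mathcal C$ be smooth and proper over the sphere spectrum. Then the circle action on $THH(\mathcal C)\otimes MU$ is trivial, and the Tate spectral sequence of $THH(\mathcal C)\otimes V$ degenerates for every complex oriented ring spectrum $V$.*

*Proof.* Apply (9.1) to $\mathcal C\otimes MU$, and note that the spectrum $V$ is a retract of $MU\otimes V$. $\square$

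By (8.3), the same holds for smooth and proper categories over $\mathbb S_W$, with $THH$ taken relative to $\mathbb S_W$ and with coefficients in $R$-modules.

We now return to ordinary rings. A dg category over a commutative ring $B$ *lifts to cobordism* if it has the form $\mathcal C\otimes_UB$. Here $U$ is one of the ring spectra of (8.3) or (9.1), the ring $B$ is a $\pi_0U$-algebra, and $\mathcal C$ is smooth and proper over $U$.

**(9.3) Corollary.** *If a dg category $\mathcal D$ over $B$ lifts to cobordism, then the circle action on $HH(\mathcal D/B)$ is trivial. The spectral sequence (1) degenerates, and there are isomorphisms of $B$-modules*
$$
HP_i(\mathcal D/B)\ \cong\ \bigoplus_{j\in\mathbb Z}HH_{i+2j}(\mathcal D/B).
$$

*Proof.* We have $HH(\mathcal D/B)=THH(\mathcal C/U)\otimes_UB$. This is a perfect complex with trivial action. $\square$

This applies to $B=\mathbb Z$, $W(k)$ and $W_n(k)$, and it includes the torsion. For schemes it has the following consequence, by a count that is standard over a field, cf. [A-B, Section 2].

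**(9.4) Corollary.** *Let $X$ be smooth and proper over $W_n(k)$, of any dimension. Assume that $\operatorname{Perf}(X)$ lifts to cobordism and that the Hochschild–Kostant–Rosenberg spectral sequence of $X$ degenerates. Then the Hodge spectral sequence of $X/W_n(k)$ degenerates at $E_1$.*

*Proof.* By [A] there is a convergent spectral sequence from $H^*_{dR}(X)((t))$ to $HP_*(X)$. Denoting total lengths over $W_n(k)$ by $l$, we get
$$
l(HP_0\oplus HP_1)\le l(H^*_{dR})\le\sum_{i,j}l\big(H^j(X,\Omega^i)\big)=l(HH_*).
$$
The outer terms are equal by (9.3), so the second inequality is an equality. $\square$
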